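# Polynomial separation bounds for sums of square roots with almost all radicands

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that almost all tuples $a_1,\dots,a_n\le N$ satisfy
$$\Big|\sum x_i\sqrt{a_i}\Big|\ge (nN\max|x_i|)^{-7n^3}$$
for *every* nonzero integer vector $x$. It suffices to randomize $O(n)$ low-order bits of each radicand. The known explicit bounds have exponent exponential in $n$, and the known bounds with small exponent are ineffective. For the proof we establish a quantitative Subspace Theorem, for real forms and integer unknowns, in which the number of subspaces is polynomial in the dimension.

## 1. Introduction

Write $\|x\|$ for the maximum norm. Two positive integers lie in the same *square class* if their product is a square. If $a_1,\dots,a_n$ lie in distinct classes, then
$$E(x)=x_1\sqrt{a_1}+\dots+x_n\sqrt{a_n}$$
is nonzero for every nonzero $x\in\mathbb Z^n$ [Bes].

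Problem 33 of the Open Problems Project asks whether $\log(1/|E(x)|)$ is polynomial in the input size. If so, the sign of $E(x)$ is computable in polynomial time. The sign problem is known to lie in the counting hierarchy [ABKM], and a recent preprint places it in $\mathsf{BPP}^{\mathsf{PP}}$ [Mei].

### Previous results

**Explicit bounds.** Burnikel, Fleischer, Mehlhorn and Schirra [BFMS] proved $|E(x)|\ge(n\max|x_i|\sqrt{a_i})^{-(2^n-1)}$. The refinements of Dubickas [Dub] and of Aymone, Figueredo, Iyer and Táfula [AFIT] have exponent $2^{n-1}-1$. Padé approximation does better for special tuples, such as large radicands very close to one another [Ben].

**Ineffective bounds.** Eisenbrand, Haeberle and Singer [EHS] deduced $|E(x)|\ge\gamma\,(n\|x\|)^{-2n}$ from Schmidt's Subspace Theorem. Their constant $\gamma=\gamma(a_1,\dots,a_n)$ is ineffective, and they asked for explicit bounds. Adiceam and Shirandami [AS] studied effectivity for random algebraic forms, in the regime where the solutions have small height compared with the forms.

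**The quantitative Subspace Theorem.** The best bound for the number of subspaces containing the large solutions of a system is $4^n n^{14}\varepsilon^{-3}$, up to constants and logarithms. It is due to Evertse and Ferretti [EF]. Evertse [Ev2, §2] raised the question of polynomial dependence on $n$.

### New results

Call a random positive integer *$p$-spread* if it lies in each square class with probability at most $p$. Throughout, $n,N\ge2$. The letter $C$ and all implied constants are absolute and effectively computable.

**Theorem 1.** *Let $a_1,\dots,a_n$ be independent $p$-spread random integers in $[1,N]$. With probability at least $1-C\,3^n\sqrt p\,\log(2/p)$, every nonzero $x\in\mathbb Z^n$ satisfies*
$$|x_1\sqrt{a_1}+\dots+x_n\sqrt{a_n}|\ \ge\ (nN\|x\|)^{-7n^3}.\tag{1}$$

The coefficients may be chosen after the radicands and may be arbitrarily large, so a union bound over $x$ is not available.

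A uniform element of any set of $M$ squarefree integers is $1/M$-spread. A uniform element of $M$ consecutive positive integers is $M^{-1/2}$-spread, since $k$ members of one class span at least $k^2$ consecutive integers. This has two consequences.

- All but a fraction $O(3^nN^{-1/4}\log N)$ of the tuples in $[1,N]^n$ satisfy (1) for all $x\ne0$.
- Take arbitrary radicands and add to each an independent uniform integer in $[0,2^{12n})$. With probability $1-O(2^{-n})$, numerical evaluation finds the sign of $E(x)$ in polynomial time for all $x$.

In fact, two random radicands suffice for the sums that involve both.

**Theorem 2.** *Fix $a_3,\dots,a_n\in[1,N]$ in distinct square classes. Let $a_1,a_2$ be independent $p$-spread random integers in $[1,N]$. With probability at least $1-Cn^{14}2^n\sqrt p\,\log(2/p)$, inequality (1) holds for every $x\in\mathbb Z^n$ with $x_1x_2\neq0$.*

For the third result, fix $0<\varepsilon\le1$, $A\ge2$, and a number field $K\subset\mathbb R$ of degree $D$. The *house* of an algebraic number is the largest modulus of its conjugates. A *system* consists of:

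- linearly independent linear forms $L_1,\dots,L_n$ in $n$ variables, with coefficients in $\mathcal O_K$ of house at most $A$;
- real numbers $c_1,\dots,c_n\le1$ with $\sum c_i=-\varepsilon$.

With $C_0$ a sufficiently large absolute constant, put
$$\Delta=|\det(L_1,\dots,L_n)|^{1/n},\qquad m=\lceil C_0\,n^{12}\varepsilon^{-2}\log(4D)\rceil .$$

**Theorem 3 (polynomial Subspace Theorem).**

*(a) For each system, the solutions $x\in\mathbb Z^n$ of*
$$|L_i(x)|\le\Delta\|x\|^{c_i}\quad(1\le i\le n),\qquad \|x\|\ge\max(A,n^{2n/\varepsilon}),$$
*lie in $O(n\varepsilon^{-1}m\log m)$ proper subspaces of $\mathbb Q^n$.*

*(b) There are $O(m\log m)$ intervals $[Y,Y^2)$ with the following property. Let $H\ge A$ lie outside them. Let $\theta\in\mathcal O_K^n$ have $\mathbb Q$-linearly independent coordinates of house at most $A$, with $|\theta_n|\ge1$. Then $|\theta\cdot x|>H^{-(n-1+\varepsilon)}$ for all $x\in\mathbb Z^n$ with $0<\|x\|\le H$.*

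Part (a) answers Evertse's question for real forms and integer unknowns.

Part (b) applies to *every* tuple of radicands in distinct classes. It gives the exponent $n-1+\varepsilon$, with constant 1, for all $\|x\|\ge N$ outside $O(n^{13}\varepsilon^{-2}\log(n/\varepsilon))$ ranges $[Y,Y^2)$. The intervals in (b) do not depend on $\theta$, so this is a quantitative statement with moving targets. Compare [RV], and [Ste] for uniformity in the exponents $c_i$.

### Outline

Section 2 shows that at any one scale, $n-1$ radicands can be completed to a counterexample to (1) by at most $4^{n-1}$ square classes. Section 3 proves Theorem 3.

To combine them, sample $u$ values of $a_1$ and $u$ values of $a_2$. All $u^2$ pairs live in a field of degree at most $2^{2u+n}$. By Theorem 3(b), their counterexamples occupy only $\mathrm{poly}(n)\,u\log 2u$ scales. By Section 2, two pairs rarely share a scale. So most pairs have no counterexample at any scale.

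## 2. Few square classes at one scale

**Lemma 4.** *Let $\varphi$ be a linear functional and $Q\ge1$. Let $V$ be a real space of dimension at most $k$, spanned by integer vectors $v$ with $\|v\|_2\le Q$ and $|\varphi(v)|\le\delta\|v\|_2$. Then $|\varphi(v)|\le k\delta Q^k\|v\|_2$ for all $v\in V$.*

*Proof.* Choose a basis $(v_i)$ among the spanning vectors and write $v=\sum s_iv_i$. By Cramer's rule, $|s_i|$ is a quotient of volumes. The denominator is the volume spanned by the basis, which is at least 1. Hadamard's inequality gives $|s_i|\,\|v_i\|_2\le Q^k\|v\|_2$. ∎

**Proposition 5.** *Let $r=n-1$, $B\ge4n^2$ and $\theta\in\mathbb R^r$. Consider the positive integers $b\le B^2$ for which some $\ell\in\mathbb Z^r$ satisfies*
$$\|\ell\|_2\le B,\qquad |(\ell\cdot\theta)^2-b|\le\delta:=B^{-3n^3}.$$
*These integers lie in at most $4^r$ square classes.*

*Proof.* Let $(\ell_i,b_i)$, $1\le i\le M$, be solutions with the $b_i$ in distinct classes. Note that $|\ell_i\cdot\theta|\ge1/\sqrt2$.

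Let $V$ be the space of rational polynomials in $z=(z_1,\dots,z_r)$ that are a quadratic form plus a constant. Its dimension is $R=\binom n2+1$. Give it the Euclidean norm on coefficients, so that $\|(u\cdot z)(v\cdot z)\|_2\le\sqrt2\|u\|_2\|v\|_2$.

Let $W\subset V$ be spanned by the polynomials $f_i=(\ell_i\cdot z)^2-b_i$. Each has norm at most $B^3$. By Lemma 4,
$$|f(\theta)|\le R\delta B^{3R}\|f\|_2\qquad(f\in W).\tag{2}$$
Define
$$T_i=\{t\in\mathbb Q^r:(\ell_i\cdot z)(t\cdot z)\in W\},\qquad T=T_1+\dots+T_M.$$

**Step 1: no $\ell_i$ lies in $T$.** By (2), every $t\in T_i$ satisfies $|t\cdot\theta|\le2R\delta B^{3R+1}\|t\|_2$.

Consider the integer matrix with $R$ rows whose columns are the coefficient vectors of
$$(\ell_i\cdot z)z_1,\ \dots,\ (\ell_i\cdot z)z_r,\ f_1,\ \dots,\ f_M.$$
The space $T_i$ is the projection of its kernel to the first $r$ coordinates. The kernel is spanned by vectors whose nonzero entries are signed minors, and each minor is at most $B^{3R}$ in modulus. So $T_i$ is spanned by integer vectors of Euclidean norm at most $B^{3R+1}$.

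If $\ell_i\in T$, Lemma 4 applied to $T$ gives
$$|\ell_i\cdot\theta|\le2Rr\,\delta B^{(3R+1)n+1}\le\delta B^{(3R+1)n+3}\le B^{-1}.$$
This is a contradiction.

It follows that the points $y_i=\ell_i/\sqrt{b_i}$ are distinct modulo $T_{\mathbb C}$. Otherwise two nonzero vectors of $\mathbb Q^r/T$ would have the irrational ratio $\sqrt{b_i/b_j}$. Choose a linear functional $\varphi$ on $\mathbb C^r$ that vanishes on $T$ and takes $M$ distinct values at the $y_i$.

**Step 2: the numbers $\varphi(y_i)$ are critical values.** Define a polynomial map of degree at most 2 by
$$\Psi:\mathbb C^r\to(V/W)_{\mathbb C},\qquad\Psi(y)=(y\cdot z)^2-1 \bmod W.$$
Then $\Psi(y_i)=0$ and $\ker d\Psi(y_i)=(T_i)_{\mathbb C}\subset\ker\varphi$.

A generic linear map $(V/W)_{\mathbb C}\to\mathbb C^r$ is injective on the images of all the $d\Psi(y_i)$, since each has dimension at most $r$. Composing it with $\Psi$ gives $q=(q_1,\dots,q_r)$, of degree at most 2, with $q(y_i)=0$ and $\ker dq(y_i)\subset\ker\varphi$. Hence each $y_i$ lifts to a point of
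$$\mathcal Y=\Big\{(y,\mu)\in\mathbb C^{2r}:\ q(y)=0,\ \ \varphi=\sum_h\mu_h\,dq_h(y)\Big\}.$$

This set is defined by $2r$ equations of degree at most 2. By Bézout's inequality [Ful, Example 12.3.1], it has at most $4^r$ irreducible components.

A tangent vector $(\dot y,\dot\mu)$ at a smooth point of a component satisfies $dq(y)\dot y=0$, and therefore $\varphi(\dot y)=0$. So $\varphi(y)$ is constant on each component, and $M\le4^r$. ∎

## 3. Proof of Theorem 3

We follow Schmidt [Sch] in using a gap between successive minima, Davenport's lemma and Roth's lemma. As in [EF], the auxiliary polynomial is of Faltings–Wüstholz type [FW].

The proofs in [Sch, EF] pass to an exterior power to turn a subspace into a hyperplane, and this causes an exponential loss. We use instead a determinantal hypersurface in fewer than $n^2$ variables.

### 3.1 Tools and parameters

Consider polynomials in $m$ blocks of variables, and fix positive integers $d_1,\dots,d_m$ with sum $|d|$. Let $\partial^\alpha$ denote the partial derivative divided by $\alpha!$. Its *order* is $\sum_j|\alpha_j|/d_j$, where $\alpha_j$ is the part of $\alpha$ in block $j$.

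The *index* of $F\neq0$ at a point is the least order of a derivative that does not vanish there. It is invariant under invertible linear substitutions within the blocks. Write $\|F\|_1$ for the sum of the moduli of the coefficients. For a reduced fraction put $\operatorname{ht}(s/t)=\max(|s|,|t|)$.

**Roth's lemma** (a special case of Evertse [Ev1, Theorem 3]). *Let $m\ge2$, and let $P\in\mathbb Z[y_1,\dots,y_m]$ be nonzero, of degree at most $d_j$ in $y_j$. Let $\xi\in\mathbb Q^m$. Suppose that*
$$d_j/d_{j+1}\ge2m^3\ \ (j<m),\qquad \operatorname{ht}(\xi_j)^{d_j}>\big(e^{|d|}\|P\|_1\big)^{(3m^3)^m}\ \ (j\le m).$$
*Then $P$ has index less than 1 at $\xi$.*

**Siegel's lemma.** *Take at most $U/(2D)$ linear forms in $U$ variables, with coefficients in $\mathcal O_K$ of house at most $B\ge1$. They have a common zero in $\mathbb Z^U\setminus\{0\}$ of norm at most $4UB$.*

*Proof.* Put $J=\lfloor4UB\rfloor$. Embed $K$ in $\mathbb R^D$ by the real and imaginary parts of its embeddings. The value vectors of the forms on $\{0,\dots,J\}^U$ fall into at most $(4UBJ+1)^{U/2}<(J+1)^U$ cubes of side $1/2$. So two of them share a cube. Their difference vanishes, since an algebraic integer of house less than 1 is zero. ∎

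Put
$$\sigma=\varepsilon/n^2,\qquad\tau=1/(8n^3),\qquad\rho=m^{-m}.$$
Call $H$ *large* if $\log H\ge m^{6m}\log A$. Since $D\le e^m$ and $n^3/\varepsilon\le m$, for large $H$ we have
$$(2nA)^{n^2D}\le H^\rho,\qquad16nD\rho\le\sigma.\tag{3}$$

A nonzero element of $\mathcal O_K$ of house at most $B$ has modulus at least $B^{1-D}$. In particular, $(nA)^{1-D}\le\Delta\le nA$.

### 3.2 Successive minima

For a system and a large $H$, let $\lambda_1\le\dots\le\lambda_n$ be the successive minima of $\mathbb Z^n$ for the norm
$$|x|_H=\max_i\frac{|L_i(x)|}{\Delta H^{c_i}}.$$
Minkowski's second theorem gives
$$H^\varepsilon/n!\le\lambda_1\cdots\lambda_n\le H^\varepsilon.\tag{4}$$

Call $H$ *exceptional* for the system if $\lambda_1\le1$. Since $\lambda_n\ge H^{\varepsilon/n}/n$, we can then fix $k$ with $1\le k<n$ such that
$$\lambda_{k+1}>1,\qquad\lambda_{k+1}/\lambda_k\ge H^\sigma/2.\tag{5}$$
To find $k$, take the largest ratio of consecutive minima, starting from the last minimum that is at most 1.

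Let $T(H)$ be the $k$-dimensional space spanned by the integer vectors with $|x|_H\le\lambda_k$. It contains every integer $x$ with $|x|_H\le1$. Call $T(H)$ *small* if it is spanned by integer vectors with $\|x\|\le H^\rho$.

The next lemma is a form of Davenport's lemma.

**Lemma 6.** *Let $H$ be large and exceptional. The pairs $(L_i,c_i)$ can be renumbered so that the following holds with $w_i=\lambda_i\Delta H^{c_i}$. There are independent $g_1,\dots,g_n\in\mathbb Z^n$, with $g_1,\dots,g_k$ spanning $T(H)$, such that the matrix $G=(L_i(g_h)/w_i)_{i,h}$ satisfies*
$$|G_{ih}|\le2^n\ \text{ for all }i,h,\qquad|G_{ih}|\le2^{n+1}H^{-\sigma}\ \text{ for }h\le k<i.$$
*Moreover, $\prod_iw_i\le(nA)^n$ and $|\log w_i|\le2n\log H$.*

*Proof.* Use the coordinates $L_i/(\Delta H^{c_i})$. Choose independent integer vectors $v_h$ with $|v_h|_H=\lambda_h$, and perform Gaussian elimination with pivoting. That is, obtain $u_h$ from $v_h$ by subtracting real multiples of $u_1,\dots,u_{h-1}$ to clear the first $h-1$ coordinates. Then renumber the remaining coordinates so that the $h$-th coordinate of $u_h$ has the largest modulus.

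Each subtraction at most doubles the norm, so $|u_h|_H\le2^{h-1}\lambda_h$. By subtracting integer multiples of $v_{h-1},\dots,v_1$ from $v_h$, we obtain an integer vector
$$g_h=u_h+\sum_{t<h}s_{ht}u_t,\qquad|s_{ht}|\le\tfrac12.$$
Only the $u_t$ with $t\le\min(i,h)$ contribute to its $i$-th coordinate. That coordinate therefore has modulus at most $2^n\lambda_{\min(i,h)}$. With (5), this gives the bounds on $G$.

The bound on $\prod w_i$ follows from (4). Since $-n\le c_i\le1$, the unit vectors show that $\lambda_n\Delta\le AH^n$. By Cramer's rule, every nonzero integer vector has $\max_i|L_i(x)|\ge(nA)^{-nD}\ge H^{-1}$, so $\lambda_1\Delta\ge H^{-2}$. Hence $H^{-n-2}\le w_i\le H^{n+2}$. ∎

### 3.3 The main step

**Proposition 7.** *There are no $m$ systems and large numbers $H_1,\dots,H_m$ such that*

- *$H_j$ is exceptional for the $j$-th system, and the associated space $T_j$ is not small;*
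- *$\log H_{j+1}\ge4m^3\log H_j$ for $j<m$.*

*Proof.* Suppose they exist. Choose $S$ sufficiently large, and choose positive multiples $d_j$ of $2n^3$ with
$$S\le d_j\log H_j\le2S.$$
Then $d_j/d_{j+1}\ge2m^3$ and $|d|\log A\le4m^{-6m}S$.

We write $\mathcal E$ for any factor of the form $A^{Cn^2D|d|}$, where $C$ may change from line to line but does not depend on $C_0$. For $C_0$ large,
$$\log\mathcal E\le m^{-5m}S.\tag{6}$$

Apply Lemma 6 to the $j$-th system, and put $k_j=\dim T_j$ and $l_j=n-k_j$. Let $\mathsf L_j$ be the matrix whose rows are the forms. Let $\mathsf g_j$ have columns $g_1,\dots,g_n$, and let $\mathsf w_j=\operatorname{diag}(w_{j1},\dots,w_{jn})$. Thus
$$\mathsf L_j\mathsf g_j=\mathsf w_jG_j.$$

The $j$-th block of variables is an $n\times l_j$ matrix. Let $\mathcal Z_j$ be the set of complex $n\times l_j$ matrices whose bottom $l_j\times l_j$ block is singular, and let $\mathcal Z=\prod_j\mathcal Z_j$.

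The set $\mathcal Z$ is the image of a polynomial map $\psi$. To define it, leave each top block free, and write each bottom block as an $l_j\times(l_j-1)$ matrix times an $(l_j-1)\times l_j$ matrix (zero if $l_j=1$). Each coordinate of $\psi$ is an integer polynomial with $\|\cdot\|_1\le n$.

**Step 1: the auxiliary polynomial.** Let $U\le n^{2|d|}$ be the dimension of the space of polynomials $F(X_1,\dots,X_m)$ that are homogeneous of degree $d_j$ in each $X_j$. Put
$$F^*(Y)=F(\mathsf L_1^{-1}Y_1,\dots,\mathsf L_m^{-1}Y_m).$$
The *weight* of a monomial in $Y$ is its value when, for all $i$ and $j$, the entries in row $i$ of $Y_j$ equal $w_{ji}$. We impose two conditions.

1. Every monomial occurring in $F^*$ has weight at most $e^{\sigma\tau mS/2}$.
2. $F^*$ has index at least $\tau m$ at every point of $\mathcal Z$.

To count condition 1, choose a monomial uniformly at random. Its log-weight is a sum of $m$ independent variables with values in $[-4nS,4nS]$. By symmetry among the variables of a block, the mean is
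$$\sum_j\frac{d_j}n\log\prod_iw_{ji}\le|d|\log(nA)\le\sigma\tau mS/4.$$
By Hoeffding's inequality, the proportion of forbidden monomials is at most
$$\exp\Big(-\frac{\sigma^2\tau^2m}{512n^2}\Big)=\exp\Big(-\frac{\varepsilon^2m}{2^{15}n^{12}}\Big)\le\frac1{4D}.$$

To count condition 2, put $e_j=d_j/(2n^3)$. Among the forms of degree $d_j$ in $Y_j$, consider those divisible by the $e_j$-th power of the determinant of the bottom block. Their relative dimension is
$$\prod_{i=1}^{nl_j-1}\frac{d_j-e_jl_j+i}{d_j+i}\ \ge\ 1-\frac{nl_j^2e_j}{d_j}\ \ge\ \frac12.$$
In each block choose a basis in which at least half the elements are so divisible, and form the product basis. By Hoeffding's inequality, all but a proportion $e^{-m/8}\le1/(4D)$ of the products have at least $m/4$ divisible factors. Those products have index at least $m/(8n^3)=\tau m$ on $\mathcal Z$.

So the two conditions form a linear system of rank at most $U/(2D)$ in the coefficients of $F$. The equations say that certain coefficients of $F^*$ and of the polynomials $(\partial^\alpha F^*)\circ\psi$ vanish.

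After multiplication by $\prod_j(\det\mathsf L_j)^{d_j}$, these equations have coefficients in $\mathcal O_K$ of house at most $\mathcal E$. Indeed, under each embedding of $K$, substituting the adjugate matrices multiplies $\|\cdot\|_1$ by at most $(nA)^{n|d|}$. Differentiating costs at most $2^{|d|}$, and substituting $\psi$ costs at most $n^{|d|}$.

Apply Siegel's lemma to a maximal independent set of these equations. We obtain a nonzero integer polynomial $F$ satisfying both conditions, with $\|F\|_1\le\mathcal E$ and $\|F^*\|_1\le\mathcal E$.

**Step 2: vanishing on rational hypersurfaces.** Put
$$\Phi(Y)=F^*(\mathsf w_1Y_1,\dots,\mathsf w_mY_m),$$
$$\widetilde F(Z)=F(\mathsf g_1Z_1,\dots,\mathsf g_mZ_m)=\Phi(G_1Z_1,\dots,G_mZ_m).$$
The polynomial $\widetilde F$ has integer coefficients. By condition 1, $\|\Phi\|_1\le\mathcal Ee^{\sigma\tau mS/2}$. Row scaling preserves $\mathcal Z$, so $\Phi$ has index at least $\tau m$ on $\mathcal Z$.

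Let $G_j'$ be $G_j$ with its bottom-left $l_j\times k_j$ block replaced by zero. It is block upper triangular, so $G_j'\mathcal Z_j\subset\mathcal Z_j$.

Take $Z\in\mathcal Z$ with entries of modulus at most $n$. Take complex matrices $V_j$ with entries of modulus at most $H_j^{-\sigma}$. By Lemma 6,
$$G_j(Z_j+V_j)=G_j'Z_j+V_j',$$
where the entries of $G_j'Z_j$ are bounded by $n^22^n$ and those of $V_j'$ by $3n^22^nH_j^{-\sigma}$.

Expand $\Phi$ about the point $(G_j'Z_j)_j\in\mathcal Z$. Only multi-indices $\beta$ of order at least $\tau m$ occur. For these, $\prod_jH_j^{-\sigma|\beta_j|}\le e^{-\sigma\tau mS}$. Hence
$$|\widetilde F(Z+V)|\le\|\Phi\|_1(4n^22^n)^{|d|}e^{-\sigma\tau mS}\le\mathcal Ee^{-\sigma\tau mS/2}.$$
If $\alpha$ has order at most 1, Cauchy's estimate in the variables $V$ gives
$$|\partial^\alpha\widetilde F(Z)|\le\mathcal Ee^{2\sigma S-\sigma\tau mS/2}<1,$$
by (6) and $\tau m\ge8$.

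Thus the integer polynomial $(\partial^\alpha\widetilde F)\circ\psi$ has modulus less than 1 on the closed unit polydisc, so it is zero. Therefore $\widetilde F$ has index greater than 1 on all of $\mathcal Z$.

Define $f_j(X_j)=\det(g_1,\dots,g_{k_j},X_j)$, using the vectors of the $j$-th system. Then $\mathsf g_j\mathcal Z_j=\{f_j=0\}$. We have shown that
$$F\text{ has index greater than 1 at every point of }\prod_j\{f_j=0\}.\tag{7}$$

**Step 3: contradiction with Roth's lemma.** Fix $j$ and omit it from the notation. Choose unit vectors $\mathbf e_a$, $a\in I$, that form a basis of $\mathbb Q^n/T$. Then $T$ is spanned by vectors
$$\mathbf e_b-\sum_{a\in I}\xi_{ab}\mathbf e_a\qquad(b\notin I),$$
with $\xi_{ab}\in\mathbb Q$. Since $T$ is not small, clearing denominators shows that some $\xi=\xi_{ab}$ has $\operatorname{ht}(\xi)>H^{\rho/n}$.

Write $I\setminus\{a\}=\{i_1,\dots,i_{l-1}\}$. On matrices with columns
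$$s_1\mathbf e_{i_1},\ \dots,\ s_{l-1}\mathbf e_{i_{l-1}},\ y\,\mathbf e_a+y'\mathbf e_b,$$
the polynomial $f$ is a nonzero constant times $s_1\cdots s_{l-1}(y+\xi y')$.

We remove all the other variables, in all blocks, one at a time. If $z$ is such a variable in block $j$, then $z\nmid f_j$. So the points with $z\ne0$ are dense in the product in (7). Dividing $F$ by the largest power of $z$ that divides it does not change its index at these points. Since "index greater than 1" is a closed condition, (7) still holds. Now set $z=0$ in $F$ and $f_j$. The new $F$ is nonzero and multihomogeneous, it satisfies (7) with the original weights $d_j$, and $\|F\|_1$ has not increased.

When this is finished, set every $y_j'=1$ and take a nonzero coefficient of a monomial in the $s$-variables. We obtain a nonzero $P\in\mathbb Z[y_1,\dots,y_m]$, of degree at most $d_j$ in $y_j$, with $\|P\|_1\le\mathcal E$. The $s$-variables are unrestricted on the components $y_j+\xi_jy'_j=0$, so $P$ has index greater than 1 at $(-\xi_1,\dots,-\xi_m)$.

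But by (6),
$$d_j\log\operatorname{ht}(\xi_j)\ge m^{-m}S/n>(3m^3)^m\,m^{-5m}S\ge(3m^3)^m\log\big(e^{|d|}\|P\|_1\big).$$
This contradicts Roth's lemma. ∎

**Corollary 8.** *There is a union $\mathcal I$ of $O(m\log m)$ intervals $[Y,Y^2)$ with the following property. Every $H\ge A$ outside $\mathcal I$ is large, and $T(H)$ is small for every system for which $H$ is exceptional.*

*Proof.* Partition $[A,\infty)$ into the intervals $[A^{2^t},A^{2^{t+1}})$. The numbers that are not large meet $O(m\log m)$ of them.

Put $q=\lceil\log_2(8m^3)\rceil$. Suppose $mq$ of the intervals contained a large $H$ that is exceptional for some system with $T(H)$ not small. Taking every $q$-th of these intervals would contradict Proposition 7. ∎

### 3.4 Small subspaces

Fix a system and a large $H$. Let $T\subset\mathbb Q^n$ have dimension $k$, where $1\le k<n$, and let $t_1,\dots,t_k$ be a basis of $T\cap\mathbb Z^n$. For $I\subset\{1,\dots,n\}$ of size $k$, put
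$$\pi_I=\det(L_i(t_h))_{i\in I,\,h\le k},\qquad c_I=\sum_{i\in I}c_i.$$
Define
$$V_H(T)=\max_I|\pi_I|\Delta^{-k}H^{-c_I},\qquad \nu(T)=\max\{-c_I:\pi_I\ne0\}\in[-n,n].$$

If $\mu_1,\dots,\mu_k$ are the successive minima of $T\cap\mathbb Z^n$ for $|\cdot|_H$, then
$$V_H(T)/k!\le\mu_1\cdots\mu_k\le k^kV_H(T).\tag{8}$$
The first inequality follows by expanding the determinants at vectors attaining the minima. For the second, choose $I$ attaining $V_H(T)$. By Cramer's rule, each normalized form $L_i/(\Delta H^{c_i})$ is, on $T$, a combination of those indexed by $I$ with coefficients of modulus at most 1. Now apply Minkowski's second theorem in these $k$ coordinates.

Suppose $T$ is spanned by integer vectors of maximum norm at most $H^\rho$. Then each $\pi_I$ is an algebraic integer of house at most $k!(nA)^kH^{k\rho}\le H^{n\rho}$. If $\pi_I\ne0$, its modulus is therefore at least $H^{-nD\rho}$. By (3),
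$$H^{\nu(T)-\sigma/8}\le V_H(T)\le H^{\nu(T)+\sigma/8}.\tag{9}$$

**Proof of Theorem 3(b).** Use the intervals of Corollary 8, and suppose the conclusion fails for some $H\notin\mathcal I$ and some $\theta$. Consider the system with forms $X_1,\dots,X_{n-1},\theta\cdot X$ and exponents $1,\dots,1,-(n-1+\varepsilon)$. Here $\Delta\ge1$, so $H$ is exceptional. Hence $T=T(H)$ is small.

The form $\theta\cdot X$ does not vanish on $T$, so $\pi_I\ne0$ for some $I$ containing $n$. Thus $\nu(T)\ge n-k+\varepsilon\ge1+\varepsilon$. On the other hand, (4), (5) and (8) give
$$V_H(T)\le k!\,\lambda_1\cdots\lambda_k\le n!\,H^\varepsilon.$$
This contradicts (9). ∎

**Proof of Theorem 3(a).** We first count the small spaces of the given system. Let $T=T(H)$ and $T'=T(H')$ be distinct small spaces of the same dimension $k$, with $H'\le H$. Both satisfy (9) at $H$.

For $|\cdot|_H$, the product of the minima of $T$ is $\lambda_1\cdots\lambda_k$. The product for $T'$ is at least $\lambda_1\cdots\lambda_{k-1}\lambda_{k+1}$, because $T'\neq T$. By (3), (5) and (8),
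$$V_H(T')\ge H^{3\sigma/4}V_H(T).$$
So $\nu(T')-\nu(T)\ge\sigma/2$. Since $\nu$ takes values in $[-n,n]$, there are $O(n^2/\sigma)$ small spaces in all.

Let $x$ be a solution and put $H=\|x\|$. If $H\notin\mathcal I$, then $H$ is exceptional and $x$ lies in the small space $T(H)$.

For the remaining solutions we use the standard gap principle. Their norms are covered by $O(n\varepsilon^{-1}m\log m)$ intervals $[Y,Y^{1+\varepsilon/(2n)}]$ with $Y\ge n^{2n/\varepsilon}$. In one such interval, $|L_i(x)|\le\Delta Y^{c_i+\varepsilon/(2n)}$. Any $n$ solutions from it therefore have determinant of modulus at most $n!\,Y^{-\varepsilon/2}<1$. This determinant is an integer, so the solutions from one interval lie in one proper subspace. ∎

## 4. Proofs of Theorems 1 and 2

**Proof of Theorem 2.** We may assume $4^np\le1$, since otherwise the claim is empty. The $n$ radicands lie in distinct classes except with probability at most $2np$.

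Call a pair $(a_1,a_2)$ *bad* if the $n$ classes are distinct and some $x$ with $x_1x_2\ne0$ violates (1). Let $\eta$ be the probability that the pair is bad. Put $B_t=(nN)^{2^t}$. The *level* of a bad pair is the least $t\ge0$ for which such an $x$ exists with
$$B_t\le nN\|x\|<B_{t+1}.$$
For this $x$, and with $B=B_{t+1}$,
$$nN\|x\|\le B,\qquad|E(x)|\le B^{-7n^3/2}.\tag{10}$$

*Claim.* For fixed $t$ and fixed $a_2$, the probability over $a_1$ that the pair is bad of level $t$ is at most $4^np$. The same holds with $a_1$ and $a_2$ exchanged.

To see this, put $\theta=(\sqrt{a_2},\dots,\sqrt{a_n})$, $\ell=(x_2,\dots,x_n)$ and $b=x_1^2a_1$. Then $b$ lies in the class of $a_1$, and $b\le B^2$ and $\|\ell\|_2\le B$. By (10),
$$|(\ell\cdot\theta)^2-b|=|E(x)|\,\big|\ell\cdot\theta-x_1\sqrt{a_1}\big|\le B^{1-7n^3/2}\le B^{-3n^3}.$$
Proposition 5 confines $a_1$ to at most $4^{n-1}$ classes, which proves the claim.

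Now take $u$ independent copies of $a_1$ and $u$ independent copies of $a_2$. They give a $u\times u$ grid of pairs. Let $Z_t$ count the bad cells of level $t$, and let $Z=\sum_tZ_t$. Then $\mathbb EZ=\eta u^2$.

For every outcome, all the square roots involved lie in one real field of degree at most $2^{2u+n}$. Apply Theorem 3(b) to this field, with $A=N$ and $\varepsilon=1$. If $Z_t>0$, then (10) forces $B_{t+1}$ into one of the intervals of that theorem. Each interval $[Y,Y^2)$ contains at most one of the numbers $B_{t+1}$. So the number of levels that occur is always at most
$$\Lambda=Cn^{14}u\log(2u).$$
By Cauchy–Schwarz, $Z^2\le\Lambda\sum_tZ_t^2$.

Consider two distinct cells. The second involves a random variable that the first does not. Condition on all the other variables. This fixes whether the first cell is bad, and its level. By the claim, both cells are bad of the same level with probability at most $\eta\,4^np$. Therefore
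$$\eta^2u^4\le\mathbb EZ^2\le\Lambda\,\mathbb E\sum_tZ_t^2\le\Lambda\big(\eta u^2+\eta\,4^np\,u^4\big).$$
So $\eta\le\Lambda(u^{-2}+4^np)$. Taking $u=\lceil2^{-n}p^{-1/2}\rceil$ gives
$$\eta\le Cn^{14}2^n\sqrt p\,\log(2/p).\qquad∎$$

**Proof of Theorem 1.** The classes are distinct except with probability at most $n^2p$. A vector with one nonzero coordinate satisfies (1) trivially. For each pair of indices, condition on the other radicands and, when their classes are distinct, apply Theorem 2. The total failure probability is at most
$$n^2p+Cn^{16}2^n\sqrt p\,\log(2/p)=O\big(3^n\sqrt p\,\log(2/p)\big).\qquad∎$$

## 5. What remains open

The worst case of Problem 33 is not settled here. Theorem 1 bounds the proportion of exceptional tuples but does not certify any particular tuple, and Theorem 3 does not locate its intervals. The exponent $7n^3$ is unlikely to be optimal; the pigeonhole principle only rules out exponents below $n-1$ [EHS]. Finally, Theorem 3(a) does not cover the $p$-adic and absolute settings of [EF].
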